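\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ang}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{\textbf{On Critical Exponents of $\II_1$ Factors and the Dimension of Hyperbolic Manifolds}}
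\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce the critical exponent of a $\II_1$ factor, the threshold of Schatten summability at which the factor begins to admit non-uniform deformations. Unlike the free Stein dimension, it involves no choice of generators, and it is unchanged by amplification. We show that it equals $n-1$ for the factor of any lattice in $\SO(n,1)^\circ$, $n\geq 3$, and $2n$ for the factor of any lattice in $\PU(n,1)$, $n\geq 2$. Within each of these two families, the group von Neumann algebra therefore determines $n$, even up to stable isomorphism. We also show that, for torsion-free hyperbolic groups, invertibility of the $\ell^2$-Laplacian in degree one is an invariant of the group factor and implies $L^2$-rigidity.
\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a finitely generated weakly dense $*$-subalgebra of a tracial von Neumann algebra $(M,\tau)$. The derivations from $A$ into the coarse bimodule $L^2(M)\otimes L^2(M)$ are counted by the first $L^2$-Betti number of Connes and Shlyakhtenko \cite{CS05}, and a closable class of them by the free Stein dimension $\sigma(A,\tau)$ of Charlesworth and Nelson \cite{CN21,CN22}. Behind both definitions is the hope that first cohomology can produce a computable number which depends only on $M$ and tells factors apart. The recent isomorphism of the free group factors \cite{OAI26} shows that neither number depends only on $M$. Shlyakhtenko \cite{Shl26} extended the isomorphism to semicircular $C^*$-algebras, and recorded as open the question of whether $L(\Gamma)$ even determines the vanishing of $\beta_1^{(2)}(\Gamma)$.

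The factors most in need of such a number come from lattices in rank one Lie groups. Cowling and Haagerup \cite{CH89} proved that lattices in $\Sp(n,1)$ and $\Sp(m,1)$ have non-isomorphic von Neumann algebras when $n\neq m$. Their invariant equals $1$ for every real or complex hyperbolic lattice. The factors of these lattices also all have the Haagerup property and are all strongly solid \cite{Sin11}. Free entropy separates surface groups from the rest \cite{BDJ08,Shl21}, but we know of no earlier result separating real hyperbolic lattices in two different dimensions $n,m\geq 3$.

In this paper we obtain an invariant from first cohomology by measuring how summable a bimodule can be while still carrying a non-trivial deformation of $M$. We call the resulting number $p_c(M)\in[2,\infty]$ the \emph{critical exponent} (see Definition~\ref{def:exponent}). It is modeled on an invariant of groups due to Shalom \cite{Sha00a}. Our main result, Theorem~\ref{thm:main}, is that for every lattice $\Gamma$, cocompact or not,
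\[
p_c(L(\Gamma))=\begin{cases} n-1 & \text{if } \Gamma<\SO(n,1)^\circ,\ n\geq 3,\\ 2n & \text{if } \Gamma<\PU(n,1),\ n\geq 2.\end{cases}
\]
In particular, \emph{the dimension of a finite volume orientable hyperbolic manifold of dimension at least three is determined by the von Neumann algebra of its fundamental group} (see Corollary~\ref{cor:dimension}).

Section~\ref{sec:prelims} collects what we need about $\ell^p$-representations and bimodules with Schatten class coefficients. In Section~\ref{sec:exponent} we define the critical exponent, show that it is a stable isomorphism invariant, and bound it from above using group cocycles. We also relate it to $L^2$-rigidity and the free Stein dimension, which belong to the endpoint $p=2$ (see Proposition~\ref{prop:L2}).

In Section~\ref{sec:cocycles} we prove the general result behind all of our lower bounds: a deformation of $L(\Gamma)$ gives rise to a non-trivial cocycle of $\Gamma$ in a representation with controlled decay (see Theorem~\ref{thm:transfer}). The usual obstacle to such a statement is that $\Gamma$ need not lie in the domain of a derivation coming from another description of the same algebra. We never differentiate the deformation. Instead we rescale its almost invariant vectors and pass to a limit. Two observations control the limit. First, the diagonal of a Schatten class operator is $p$-summable in \emph{every} orthonormal basis. Second, the vectors on which the deformation fails to be close to the identity have small support, and their matrix coefficients are dominated by those of their absolute values, on which $\Gamma$ acts by ordinary conjugation.

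In Section~\ref{sec:gap} we specialize to $p=2$. For a class of groups which includes the non-elementary torsion-free hyperbolic groups, we show that $L(\Gamma)$ determines whether $\Gamma$ has an unbounded cocycle into a representation weakly contained in the regular one. For finitely presented groups in this class, this means that a spectral gap for the $\ell^2$-Laplacian in degree one, which is a quantitative form of $\beta_1^{(2)}(\Gamma)=0$, is a von Neumann algebra invariant (see Theorem~\ref{thm:gap}).

The computation for lattices occupies Section~\ref{sec:lattices}. There we also deduce that the factors of lattices in $\SO(n,1)^\circ$, $n\geq 4$, and $\PU(n,1)$, $n\geq 2$, are $L^2$-rigid, and that none of them is a free factor of a free group factor (see Corollaries~\ref{cor:L2} and \ref{cor:free}).

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
We write $(M,\tau)$ for a von Neumann algebra with separable predual and a faithful normal tracial state. Two $\II_1$ factors are \emph{stably isomorphic} if one is isomorphic to an amplification of the other. For a countable group $\Gamma$, the canonical unitaries in $L(\Gamma)$ are denoted $u_g$. Inner products are linear in the first variable, and a set of vectors is \emph{total} if its span is dense.

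An \emph{$M$-bimodule} is a Hilbert space with commuting normal left and right actions of $M$. We write $\cH\prec\cK$, and say $\cH$ is \emph{weakly contained} in $\cK$, if each element of the algebraic tensor product $M\otimes M^\circ$ has norm on $\cH$ at most its norm on $\cK$. We use the same symbol for weak containment of unitary representations.

\subsection{Representations and Cocycles}
Let $\pi$ be a unitary representation of a countable group $\Gamma$. For a finitely supported $a\colon\Gamma\to\C$ we put $\pi(a)=\sum_g a(g)\pi(g)$. The left regular representation is denoted $\lambda$, and the conjugation representation on $\ell^2(\Gamma\setminus\{1\})$ is denoted $\kappa$. By a \emph{weight} we mean a finitely supported function $f\colon\Gamma\to[0,\infty)$ with $f(g^{-1})=f(g)$.

Let $2\leq p<\infty$, with conjugate exponent $p'$. We call $\pi$ an \emph{$\ell^p$-representation} if the vectors $\xi$ with $\ang{\pi(\cdot)\xi,\xi}\in\ell^p(\Gamma)$ form a total set. We call $\pi$ \emph{weakly $\ell^p$} if it is weakly contained in an $\ell^p$-representation. Both properties survive tensoring with an arbitrary representation. For a weight $f$, set
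\[
r_p(f):=\limsup_{n\to\infty}\|f^{*n}\|_{p'}^{1/n}.
\]
Note that $r_2(f)\leq\|\lambda(f)\|$. The next lemma is the argument of Cowling, Haagerup, and Howe \cite{CHH88}.

\begin{lem}\label{lem:CHH}
If $\pi$ is weakly $\ell^p$, $f$ is a weight, and $|a|\leq f$, then $\|\pi(a)\|\leq r_p(f)$.
\end{lem}
\begin{proof}
We may assume $\pi$ is an $\ell^p$-representation. Put $T=\pi(a)^*\pi(a)$. If $\varphi=\ang{\pi(\cdot)\xi,\xi}$ lies in $\ell^p(\Gamma)$, then
\[
\ang{T^n\xi,\xi}\leq\sum_g f^{*2n}(g)|\varphi(g)|\leq\|f^{*2n}\|_{p'}\|\varphi\|_p .
\]
Hence the spectral projection of $T$ for $(r_p(f)^2,\infty)$ annihilates $\xi$. Such vectors are total, so this projection is zero.
\end{proof}

A \emph{cocycle} for $\pi$ is a map $c$ from $\Gamma$ to the space of $\pi$ with $c(gh)=c(g)+\pi(g)c(h)$. It is bounded if and only if it is a \emph{coboundary} $g\mapsto\pi(g)\eta-\eta$, and $H^1(\Gamma,\pi)$ is the space of cocycles modulo coboundaries. Given a finite symmetric generating set $S$, we call $c$ \emph{harmonic} if $\sum_{s\in S}c(s)=0$. A harmonic coboundary is zero, because
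\[
\sum_{s\in S}\|\pi(s)\eta-\eta\|^2=-2\,\mathrm{Re}\sum_{s\in S}\ang{\pi(s)\eta-\eta,\eta}.
\]

\subsection{Bimodules with Schatten Class Coefficients}\label{subsec:schatten}
Let $\cS_p$ denote the Schatten $p$-class. Conditions of the following kind appear in \cite{CIW21,BCW24}.

\begin{defi}
A vector $\xi$ in an $M$-bimodule is an \textbf{$\cS_p$-vector} if there is $T\in\cS_p(L^2(M))$ with
\[
\ang{x\xi y^*,\xi}=\ang{Tx,y}\qquad\text{for all }x,y\in M.
\]
An \textbf{$\cS_p$-bimodule} is one in which such vectors are total. A bimodule is \textbf{weakly $\cS_p$} if it is weakly contained in an $\cS_p$-bimodule.
\end{defi}

The coarse bimodule is an $\cS_p$-bimodule for every $p$, since an elementary tensor of elements of $M$ gives an operator $T$ of rank at most one. The class of weakly $\cS_p$ bimodules grows with $p$ and is closed under direct sums and sub-bimodules. It has two further permanence properties. Suppose $\cH$ is weakly $\cS_p$ over $M$.
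\begin{itemize}
\item If $Q\subset M$ is a von Neumann subalgebra with unit $q$, then $q\cH q$ is weakly $\cS_p$ over $Q$. Indeed, the operator attached to $q\xi q$ is a multiple of the compression to $L^2(Q)$ of the operator attached to $\xi$.
\item $M_n(\C)\otimes\cH$ is weakly $\cS_p$ over $M_n(\C)\otimes M$, as one sees from elementary tensors.
\end{itemize}

For a unitary representation $\pi$ of $\Gamma$ on $H$, let $\cH_\pi$ be the $L(\Gamma)$-bimodule $H\otimes\ell^2(\Gamma)$ with actions $u_g(\xi\otimes\delta_h)u_k=\pi(g)\xi\otimes\delta_{ghk}$.

\begin{lem}\label{lem:dictionary}
Let $\Gamma$ be a countable group.
\begin{enumerate}[label=(\arabic*)]
\item If $\pi$ is weakly $\ell^p$, then $\cH_\pi$ is weakly $\cS_p$.
\item If $\cH$ is any weakly $\cS_p$ bimodule over $L(\Gamma)$, then the representation $\xi\mapsto u_g\xi u_g^*$ of $\Gamma$ on $\cH$ is weakly $\ell^p$.
\end{enumerate}
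\end{lem}
\begin{proof}
\textbf{(1):} Let $\varphi=\ang{\pi(\cdot)\xi,\xi}$, and let $m_\varphi$ be multiplication by $\varphi$ on $\ell^2(\Gamma)$. Then
\[
\ang{x(\xi\otimes\delta_h)y^*,\xi\otimes\delta_h}=\ang{m_\varphi x,u_hyu_h^*}.
\]
So $\cH_\pi$ is an $\cS_p$-bimodule when $\pi$ is an $\ell^p$-representation. If $\pi\prec\rho$, then $\varphi$ is a bounded pointwise limit of finite sums of positive definite coefficients of $\rho$. By the same formula, the functional on $L(\Gamma)\otimes L(\Gamma)^\circ$ given by $\xi\otimes\delta_1$ is a limit of finite sums of vector functionals of $\cH_\rho$. The vectors $\xi\otimes\delta_1$ generate $\cH_\pi$, so $\cH_\pi\prec\cH_\rho$.

\textbf{(2):} Weak containment of bimodules gives weak containment of the conjugation representations, so we may assume $\cH$ is an $\cS_p$-bimodule. For an $\cS_p$-vector $\xi$ we have $\ang{u_g\xi u_g^*,\xi}=\ang{Tu_g,u_g}$. Since the $u_g$ are orthonormal, this function has $\ell^p$-norm at most $\|T\|_{\cS_p}$.
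\end{proof}

\section{The Critical Exponent}\label{sec:exponent}

The deformations we use are a variant of Popa's s-malleable deformations \cite{Pop06}. We allow non-unital inclusions so that they pass directly to corners.

\begin{defi}\label{def:exponent}
Let $(M,\tau)$ be a tracial von Neumann algebra with unit $e$, and let $2\leq p<\infty$. A \textbf{$p$-deformation} of $M$ is a sequence $(N_k,\theta_k)_{k\in\N}$ such that:
\begin{enumerate}[label=(\alph*)]
\item $N_k$ is a von Neumann algebra containing $M$, not necessarily unitally, with a faithful normal finite trace extending $\tau$ (and also denoted $\tau$);
\item $\theta_k$ is a trace-preserving automorphism of $N_k$ with $\theta_k^2=\mathrm{id}$;
\item the $M$-bimodule $L^2(eN_ke)\ominus L^2(M)$ is weakly $\cS_p$;
\item $\|\theta_k(x)-x\|_2\to0$ for every $x\in M$.
\end{enumerate}
It is \textbf{uniform} if the convergence in (d) is uniform on the unit ball of $M$. We say $M$ is \textbf{$p$-rigid} if all of its $p$-deformations are uniform. The \textbf{critical exponent} of $M$ is
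\[
p_c(M):=\inf\{p\geq 2\colon M\text{ is not $p$-rigid}\}\in[2,\infty].
\]
\end{defi}

A $p$-deformation is a $q$-deformation for all $q\geq p$, so $M$ is $p$-rigid for $p<p_c(M)$ and fails to be for $p>p_c(M)$. A factor with property (T) in the sense of \cite{CJ85} has $p_c(M)=\infty$.

\begin{prop}\label{prop:stable}
For $\II_1$ factors, $p$-rigidity and the critical exponent are invariant under stable isomorphism.
\end{prop}
\begin{proof}
Let $(N_k,\theta_k)$ be a non-uniform $p$-deformation of $M$. As stable isomorphism is symmetric, it suffices to produce non-uniform $p$-deformations of $M_n(\C)\otimes M$ and of $qMq$, for a non-zero projection $q\in M$. For the former we take $(M_n(\C)\otimes N_k,\mathrm{id}\otimes\theta_k)$. For the latter we keep $(N_k,\theta_k)$ and rescale the trace. Both are $p$-deformations by Subsection~\ref{subsec:schatten}, and the first is clearly not uniform.

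For the second, choose partial isometries $w_1,\ldots,w_d\in M$ with $w_i^*w_i\leq q$ and $\sum_i w_iw_i^*=e$. Every $x\in M$ equals $\sum_{i,j}w_i(w_i^*xw_j)w_j^*$, and $\|\theta_k(w_i)-w_i\|_2\to0$. So uniform convergence on the unit ball of $qMq$ would imply uniform convergence on the unit ball of $M$.
\end{proof}

Upper bounds on the critical exponent come from the Gaussian deformation of a cocycle (see \cite{PS12,Sin11}).

\begin{prop}\label{prop:gaussian}
Let $\pi$ be an orthogonal representation of a countable group $\Lambda$ whose complexification $\pi_\C$ is weakly $\ell^p$. If $\pi$ has an unbounded cocycle $b$, then $L(\Lambda)$ is not $p$-rigid.
\end{prop}
\begin{proof}
Let $\Lambda\curvearrowright Y$ be the Gaussian action of $\pi$ and put $N=L^\infty(Y)\rtimes\Lambda$. Thus $L^\infty(Y)$ is generated by unitaries $W(\xi)$, indexed by the vectors of $\pi$, with
\[
W(\xi)W(\eta)=W(\xi+\eta),\qquad\tau(W(\xi))=e^{-\|\xi\|^2},\qquad u_gW(\xi)u_g^*=W(\pi(g)\xi).
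\]
For $t>0$, the formulas $\theta_t(W(\xi))=W(-\xi)$ and $\theta_t(u_g)=W(tb(g))u_g$ define a trace-preserving automorphism of $N$ with $\theta_t^2=\mathrm{id}$. We have
\begin{equation}\label{eqn:multiplier}
E_{L(\Lambda)}(\theta_t(u_g))=e^{-t^2\|b(g)\|^2}u_g .
\end{equation}
Hence $\theta_t\to\mathrm{id}$ pointwise on $L(\Lambda)$ as $t\to0$, while $\sup_g\|\theta_t(u_g)-u_g\|_2^2=2$ for each $t$.

Finally, $L^2(N)\ominus L^2(L(\Lambda))\cong\cH_\rho$, where $\rho$ is the Koopman representation on $L^2(Y)\ominus\C$. This is the sum of the positive symmetric powers of $\pi_\C$, so it is contained in $\pi_\C\otimes\bigoplus_{j\geq0}\pi_\C^{\otimes j}$ and is weakly $\ell^p$. By Lemma~\ref{lem:dictionary}.(1), $(N,\theta_{1/k})_{k}$ is a $p$-deformation.
\end{proof}

Peterson's notion of $L^2$-rigidity \cite{Pet09} and the free Stein dimension both concern the endpoint $p=2$. As in \cite{DI16}, we call a $\II_1$ factor $M$ \emph{$L^2$-rigid} if, for every densely defined real closable derivation $\delta$ from $M$ into a multiple of the coarse bimodule, the semigroup $\phi_t=\exp(-t\delta^*\bar\delta)$ converges to the identity uniformly in $\|\cdot\|_2$ on the unit ball. A finite set $F\subset M$ is a \emph{non-amenability set} if $\|\xi\|\leq C\sum_{x\in F}\|[x,\xi]\|$ for some constant $C$ and all $\xi$ in the coarse bimodule. The following proposition is not used in the computation of critical exponents.

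\begin{prop}\label{prop:L2}
A $2$-rigid $\II_1$ factor $M$ is $L^2$-rigid. Moreover, $\sigma(A,\tau)=1$ for every finitely generated weakly dense unital $*$-subalgebra $A\subset M$ which contains a non-amenability set.
\end{prop}
\begin{proof}
Let $\delta$ and $\phi_t$ be as above. We use Dabrowski's dilation theorem \cite{Dab10} (see also \cite[Section 3]{DI16} and \cite{dSHHS21}). It provides a tracial von Neumann algebra $\widetilde M\supset M$, a trace-preserving flow $\alpha_t$, and a trace-preserving time reversal $\beta$ with
\[
\beta^2=\mathrm{id},\qquad\beta|_M=\mathrm{id},\qquad\beta\alpha_t=\alpha_{-t}\beta,\qquad E_M\circ\alpha_t|_M=\phi_t\quad(t\geq0).
\]
Furthermore, if $N_t$ is generated by $M$ and $\alpha_t(M)$, then $L^2(N_t)\ominus L^2(M)$ embeds in a multiple of the coarse bimodule. The involution $\theta_t=\alpha_t\beta$ exchanges $M$ and $\alpha_t(M)$, and so preserves $N_t$. For $x\in M$,
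\[
\|\phi_t(x)-x\|_2^2\leq\|\theta_t(x)-x\|_2^2=2\ang{x-\phi_t(x),x}.
\]
Thus $(N_{t_k},\theta_{t_k})$ is a $2$-deformation whenever $t_k\to0$, and its uniformity gives that of $\phi_{t_k}$. So $M$ is $L^2$-rigid, and the last assertion is \cite[Theorem 5.1]{CN22} and the comment following it.
\end{proof}

\section{From Deformations to Cocycles}\label{sec:cocycles}

In this section we prove a converse to Proposition~\ref{prop:gaussian}. Nothing is assumed about the position of the group relative to the deformation. We start with a classical trace inequality.

\begin{lem}\label{lem:polar}
For $x,y$ in a von Neumann algebra with a finite trace $\tau$,
\[
|\tau(y^*x)|^2\leq\tau(|x||y|)\,\tau(|x^*||y^*|).
\]
\end{lem}
\begin{proof}
Let $x=v|x|$ and $y=w|y|$ be the polar decompositions. Then $\tau(y^*x)$ is the trace of the product of $|x|^{1/2}|y|^{1/2}$ and $|y|^{1/2}w^*v|x|^{1/2}$. Since $v|x|v^*=|x^*|$ and $w|y|w^*=|y^*|$, these two elements have squared $2$-norms $\tau(|x||y|)$ and $\tau(|x^*||y^*|)$. Now apply the Cauchy--Schwarz inequality.
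\end{proof}

\begin{thm}\label{thm:transfer}
Let $\Gamma$ be a finitely generated group and $2\leq p<\infty$. If $L(\Gamma)$ is not $p$-rigid, then $\Gamma$ has a unitary representation $\pi$ on a separable Hilbert space such that $H^1(\Gamma,\pi)\neq0$ and
\begin{equation}\label{eqn:goal}
\|\pi(a)\|\leq\max\{r_p(f),\|\kappa(f)\|\}
\end{equation}
whenever $f$ is a weight and $|a|\leq f$.
\end{thm}
\begin{proof}
Write $m(f)$ for the right-hand side of (\ref{eqn:goal}). Let $(N_k,\theta_k)$ be a non-uniform $p$-deformation of $M=L(\Gamma)$, and let $e$ be the unit of $M$. Throughout the proof, $f$ is a weight and $|a|\leq f$.

\medskip\noindent\textbf{Step 1: conjugation.} Let $\Ad_k$ be the representation of $\Gamma$ by conjugation on
\[
L^2(eN_ke)=\C e\oplus\ell^2(\Gamma\setminus\{1\})\oplus\left(L^2(eN_ke)\ominus L^2(M)\right).
\]
On the second summand it is the permutation representation $\kappa$, so that $\|\kappa(a)\|\leq\|\kappa(f)\|$. On the third it is weakly $\ell^p$ by Lemma~\ref{lem:dictionary}.(2). Lemma~\ref{lem:CHH} therefore gives
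\begin{equation}\label{eqn:conjugation}
|\ang{\Ad_k(a)x,y}|\leq m(f)\|x\|_2\|y\|_2+\|f\|_1|\tau(x)||\tau(y)|,\qquad x,y\in eN_ke.
\end{equation}

\medskip\noindent\textbf{Step 2: twisted conjugation.} Define unitary representations of $\Gamma$ on the spaces $H_k:=\theta_k(e)L^2(N_k)e$ by
\[
\pi_k(g)\xi:=\theta_k(u_g)\,\xi\,u_g^*,
\]
and put $\Omega_k:=\theta_k(e)e\in H_k$. Then
\begin{equation}\label{eqn:Omega}
\|\pi_k(g)\Omega_k-e\|_2\leq\|\theta_k(u_g)-u_g\|_2\to0\qquad\text{for all }g\in\Gamma.
\end{equation}
Let $\zeta_k$ be the projection of $\Omega_k$ onto the $\pi_k$-invariant vectors. By linearity and normality, $\theta_k(x)\zeta_k=\zeta_kx$ for all $x\in M$. So for $x$ in the unit ball of $M$,
\[
\|\theta_k(x)-x\|_2=\|\theta_k(x)(\theta_k(e)-\zeta_k)+(\zeta_k-e)x\|_2\leq\|\theta_k(e)-\zeta_k\|_2+\|\zeta_k-e\|_2.
\]
If $\|\Omega_k-\zeta_k\|_2$ tended to zero, the deformation would thus be uniform. After passing to a subsequence, we may assume
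\begin{equation}\label{eqn:noninvariant}
\|\Omega_k-\zeta_k\|_2^2\geq\epsilon>0\qquad\text{for all }k.
\end{equation}

Fix a free ultrafilter $\omega$ on $\N$, and let $(H,\Pi)$ be the Hilbert space ultraproduct of the representations $(H_k,\pi_k)$. By (\ref{eqn:Omega}), $\Omega:=(\Omega_k)_k$ is an invariant unit vector.

\medskip\noindent\textbf{Step 3: the norm estimate.} We claim that
\begin{equation}\label{eqn:perp}
\|\Pi(a)|_{\Omega^\perp}\|\leq m(f).
\end{equation}
Let $H_0\subset H$ be the closure of the set of vectors $(x_k)_k$ with $x_k\in\theta_k(e)N_ke$ and $\sup_k\|x_k\|<\infty$. This subspace contains $\Omega$ and is $\Pi$-invariant. So $\Omega^\perp$ is the direct sum of the invariant subspaces $H_0\ominus\C\Omega$ and $H_0^\perp$, which we may treat separately.

Let $x=(x_k)_k$ and $y=(y_k)_k$ be bounded in operator norm. Then $\|x_k-ex_k\|_2\to0$ and $\|\pi_k(g)x_k-\Ad_k(g)(ex_k)\|_2\to0$, and likewise for $y$. Also $\ang{x_k,\Omega_k}=\tau(ex_k)$. Applying (\ref{eqn:conjugation}) to $ex_k$ and $ey_k$ yields
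\[
|\ang{\Pi(a)x,y}|\leq m(f)\|x\|\|y\|+\|f\|_1|\ang{x,\Omega}||\ang{y,\Omega}|,
\]
where the norms are those of $H$. This extends by continuity to all $x,y\in H_0$, and proves the claim on $H_0\ominus\C\Omega$.

Now let $x,y\in H_0^\perp$. By density we can represent them by elements $x_k,y_k\in\theta_k(e)N_ke$, with no uniform bound on operator norms. If $x_k=v_k|x_k|$ is the polar decomposition, then $v=(v_k)_k$ lies in $H_0$. Consequently
\begin{equation}\label{eqn:small}
\lim_{k\to\omega}\|x_k\|_1=\lim_{k\to\omega}\tau(v_k^*x_k)=\ang{x,v}=0 .
\end{equation}
The element $z=\pi_k(g)x_k$ satisfies $|z|=u_g|x_k|u_g^*$ and $|z^*|=\theta_k(u_g)|x_k^*|\theta_k(u_g)^*$. Put $x_k':=\theta_k(|x_k^*|)$ and $y_k':=\theta_k(|y_k^*|)$. These are positive elements of $eN_ke$, as are $|x_k|$ and $|y_k|$. Since $\theta_k$ is a trace-preserving involution, Lemma~\ref{lem:polar} gives
\[
|\ang{\pi_k(g)x_k,y_k}|\leq\ang{\Ad_k(g)|x_k|,|y_k|}^{1/2}\ang{\Ad_k(g)x_k',y_k'}^{1/2}.
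\]
The elements $|x_k|$ and $x_k'$ have the same $1$-norm and $2$-norm as $x_k$, and similarly for $y_k$. So summing against $f$, and using the Cauchy--Schwarz inequality and then (\ref{eqn:conjugation}), we obtain
\begin{align*}
|\ang{\pi_k(a)x_k,y_k}|&\leq\ang{\Ad_k(f)|x_k|,|y_k|}^{1/2}\ang{\Ad_k(f)x_k',y_k'}^{1/2}\\
&\leq m(f)\|x_k\|_2\|y_k\|_2+\|f\|_1\|x_k\|_1\|y_k\|_1 .
\end{align*}
By (\ref{eqn:small}) and its analogue for $y$, the last term vanishes along $\omega$. This proves (\ref{eqn:perp}).

\medskip\noindent\textbf{Step 4: the cocycle.} We rescale almost invariant vectors, following Mok, Korevaar--Schoen, and Shalom \cite{Mok95,KS97,Sha00b}; the spectral form of the argument is taken from Ozawa \cite{Oza18}. Let $S$ be a finite symmetric generating set and put
\[
L_k:=1-\frac1{|S|}\sum_{s\in S}\pi_k(s).
\]
This is a positive operator whose kernel consists of the invariant vectors. The spectral measure of $L_k$ at $\Omega_k$ gives mass at least $\epsilon$ to $(0,2]$ by (\ref{eqn:noninvariant}), and its first moment tends to zero by (\ref{eqn:Omega}). Hence its support contains a number $t_k>0$ with $t_k\to0$. Let $\xi_k$ be the non-zero vector $1_{[t_k/2,2t_k]}(L_k)\Omega_k$ divided by its norm, and set
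\[
c_k(g):=t_k^{-1/2}(\pi_k(g)\xi_k-\xi_k).
\]
Then
\[
\frac1{|S|}\sum_{s\in S}\|c_k(s)\|^2=\frac{2\ang{L_k\xi_k,\xi_k}}{t_k}\in[1,4],\qquad\bigg\|\frac1{|S|}\sum_{s\in S}c_k(s)\bigg\|=\frac{\|L_k\xi_k\|}{t_k^{1/2}}\leq2t_k^{1/2}.
\]
By the cocycle identity, $(c_k(g))_k$ is bounded for each $g$. So $c(g):=(c_k(g))_k$ defines a non-zero harmonic cocycle for $\Pi$. Let $\pi$ be the restriction of $\Pi$ to the closed span of $c(\Gamma)$, which is separable and invariant. Then $H^1(\Gamma,\pi)\neq0$.

It remains to verify (\ref{eqn:goal}). If $\Omega^\perp$ contains a non-zero invariant vector, then (\ref{eqn:perp}) forces $m(f)\geq\|f\|_1$ for all weights $f$, and (\ref{eqn:goal}) holds trivially. Otherwise the invariant unit vector $\xi=(\xi_k)_k$ is a multiple of $\Omega$. The map $J_k\eta:=\theta_k(\eta)^*$ is an antiunitary involution of $H_k$ which commutes with $\pi_k$ and fixes $\Omega_k$. It therefore fixes $\xi_k$ and $c_k(g)$, so the inner product of these two vectors is real. Thus
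\[
\ang{c_k(g),\xi_k}=-\tfrac12t_k^{1/2}\|c_k(g)\|^2\to0 .
\]
Hence $c$ takes values in $\xi^\perp=\Omega^\perp$, and (\ref{eqn:goal}) follows from (\ref{eqn:perp}).
\end{proof}

\begin{rem}
The condition $\theta_k^2=\mathrm{id}$ cannot be dropped from Definition~\ref{def:exponent}. If $\Gamma$ has infinite abelianization, as many hyperbolic lattices do, then characters of $\Gamma$ give automorphisms of $N_k=L(\Gamma)$ which converge to the identity pointwise but not uniformly. The last paragraph of the proof is what excludes the corresponding cocycles into the trivial representation.
\end{rem}

\section{Spectral Gap in Degree One}\label{sec:gap}

In this section we show that for $p=2$ the two preceding sections often combine into an exact characterization. A finitely generated group has the \emph{rapid decay property} if there are $C,d>0$ with $\|\lambda(a)\|\leq C(1+R)^d\|a\|_2$ for all $a$ supported on the word ball of radius $R$. Hyperbolic groups have this property \cite{Jol90,dlH88}. In a torsion-free hyperbolic group, centralizers of non-trivial elements are cyclic. So the following theorem applies to all non-elementary torsion-free hyperbolic groups.

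\begin{thm}\label{thm:gap}
Let $\Gamma$ be a finitely generated non-amenable group with the rapid decay property, in which every non-trivial element has amenable centralizer. The following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $L(\Gamma)$ is $2$-rigid;
\item $H^1(\Gamma,\pi)=0$ for every unitary representation $\pi\prec\lambda$.
\end{enumerate}
If $\Gamma$ is finitely presented, they are also equivalent to:
\begin{enumerate}[label=(\arabic*),start=3]
\item the Laplacian $\Delta_1=d_0d_0^*+d_1^*d_1$ on square-summable $1$-cochains of the Cayley $2$-complex is invertible.
\end{enumerate}
\end{thm}
\begin{proof}
If $\pi\prec\lambda$, then $\pi$ viewed as an orthogonal representation has complexification $\pi\oplus\bar\pi\prec\lambda$, and $\lambda$ is an $\ell^2$-representation. So (1) implies (2) by Proposition~\ref{prop:gaussian}.

Suppose (1) fails, and let $\pi$ be given by Theorem~\ref{thm:transfer}. The representation $\kappa$ is a direct sum of quasi-regular representations with amenable stabilizers, so $\kappa\prec\lambda$. Thus $\|\pi(a)\|\leq\|\lambda(f)\|$ whenever $f$ is a weight and $|a|\leq f$. Taking $f(g)=|a(g)|+|a(g^{-1})|$, we find for $a$ supported on the ball of radius $R$ that
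\[
\|\pi(a)\|\leq2C(1+R)^d\|a\|_2\leq2C(1+R)^d\|\lambda(a)\|.
\]
Applying this to $(a^**a)^{*n}$ gives $\|\pi(a)\|^{2n}\leq2C(1+2nR)^d\|\lambda(a)\|^{2n}$ for all $n$. Hence $\pi\prec\lambda$, and (2) fails.

Finally, for a finite presentation, $\Delta_1$ is a positive matrix over $C_r^*(\Gamma)$. Its kernel in a representation $\pi\prec\lambda$ is the orthogonal complement of the coboundaries within the cocycles. As $\Gamma$ is non-amenable, $\pi$ has no almost invariant vectors, so the coboundaries are closed and this kernel is $H^1(\Gamma,\pi)$. A positive element of a unital $C^*$-algebra is invertible exactly when it is injective in every representation. So (2) and (3) are equivalent.
\end{proof}

The hypotheses of the theorem force $\Gamma$ to be i.c.c., so by Proposition~\ref{prop:stable} conditions (2) and (3) depend only on the stable isomorphism class of $L(\Gamma)$ among the groups considered. Moreover, the implication from (1) to (2) holds for every countable group. Together with Proposition~\ref{prop:L2}, this gives a case of the question from \cite{Shl26} in which no soficity is assumed.

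\begin{cor}
Let $\Gamma$ be as in Theorem~\ref{thm:gap} and satisfy (2). Then $L(\Gamma)$ is $L^2$-rigid. If $\Lambda$ is any i.c.c.\ group with $L(\Lambda)$ stably isomorphic to $L(\Gamma)$, then $\Lambda$ also satisfies (2), and in particular $\beta_1^{(2)}(\Lambda)=0$.
\end{cor}

\section{Real and Complex Hyperbolic Lattices}\label{sec:lattices}

In this section $G$ is $\SO(n,1)^\circ$ or $\PU(n,1)$ with $n\geq2$. Lattices in $G$ are finitely generated, and they are i.c.c.\ by the Borel density theorem. Shalom \cite{Sha00a} found the best integrability of matrix coefficients for a representation of such a lattice with non-zero first cohomology. The representation produced by Theorem~\ref{thm:transfer} satisfies only norm bounds, so we prove a version of his result under that weaker hypothesis.

Let $X=G/K$ be the associated hyperbolic space with base point $o=K$, normalized so that its largest sectional curvature is $-1$. Along a geodesic, the normal directions split into parallel subspaces of curvature $-1$ and $-4$. Their dimensions $(m_1,m_2)$ are $(n-1,0)$ in the real case and $(2n-2,1)$ in the complex case. The sphere of radius $r$ has area proportional to $A(r)=\sinh^{m_1}(r)\sinh^{m_2}(2r)$, and the volume entropy is
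\[
D:=m_1+2m_2=\begin{cases}n-1&\text{if }G=\SO(n,1)^\circ,\\2n&\text{if }G=\PU(n,1).\end{cases}
\]
Put $|g|:=d(o,go)$, $B_R:=\{g\in G\colon|g|\leq R\}$, and $w_s(g):=e^{-s|g|}$. The Haar measure of $B_R$ is comparable to $e^{DR}$ for $R\geq1$.

Let $\beta$ be the Busemann function of a geodesic ray from $o$, so that $\beta(x)=-d(o,x)$ on the ray. It is smooth and $1$-Lipschitz, and $\Delta\beta=D$ for the Laplace--Beltrami operator $\Delta$. We use two standard facts about the spherical functions $\varphi_s(g):=\int_Ke^{-s\beta(kgo)}\,dk$.
\begin{itemize}
\item For $s>D/2$ one has $\varphi_s(g)\leq C_se^{(s-D)|g|}$ (see \cite[Chapter IV]{Hel84}).
\item For $0\leq s\leq D$ the function $\varphi_s$ is positive definite (see \cite{Kos69,FH74}).
\end{itemize}
The first of these implies that for $s>D/2$ and $R\geq1$,
\begin{equation}\label{eqn:busemann}
\int_{B_R}e^{-s\beta(go)}\,dg\leq Ce^{sR},
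\end{equation}
with $C$ independent of $R$ and of the ray. If $\Gamma<G$ is discrete, there is a neighborhood $U\subset B_1$ of the identity whose translates $\gamma U$ are disjoint. Comparing sums with integrals over these translates shows that (\ref{eqn:busemann}) also holds for the counting measure on $\Gamma$. It shows as well that $|\Gamma\cap B_R|\leq Ce^{DR}$, so that $w_s\in\ell^1(\Gamma)$ for $s>D$.

Let $H$ be either $G$ or a discrete subgroup, with its Haar measure, and let $f_R$ be the indicator function of $H\cap B_R$. We call a unitary representation $\rho$ of $H$ \emph{$s$-summable} if the vectors $\xi$ with $\int_H|\ang{\rho(g)\xi,\xi}|w_s(g)\,dg<\infty$ form a total set.

\begin{lem}\label{lem:convolution}
Let $s>D/2$. There is a constant $C$, depending only on $H$ and $s$, such that for all $R\geq1$:
\begin{enumerate}[label=(\arabic*)]
\item $f_R^{*j}\leq(Ce^{sR})^jw_s$ for all $j\geq1$;
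\item $\|\rho(a)\|\leq Ce^{sR}$ whenever $\rho$ is $s$-summable and $a$ is a measurable function with $|a|\leq f_R$.
\end{enumerate}
\end{lem}
\begin{proof}
Given $g\in H$, let $\beta$ be the Busemann function of a ray from $o$ through $go$. For $h\in H$ we have $|h^{-1}g|=d(ho,go)\geq\beta(ho)-\beta(go)=\beta(ho)+|g|$. So by (\ref{eqn:busemann}),
\[
(f_R*w_s)(g)=\int_{H\cap B_R}e^{-s|h^{-1}g|}\,dh\leq Ce^{sR}w_s(g).
\]
We may take $C\geq1$. Since $f_R\leq e^{sR}w_s$, (1) follows by induction. For (2), put $T=\rho(a)^*\rho(a)$. By (1),
\[
\ang{T^j\xi,\xi}\leq(Ce^{sR})^{2j}\int_H|\ang{\rho(g)\xi,\xi}|w_s(g)\,dg,
\]
and we conclude as in Lemma~\ref{lem:CHH}.
\end{proof}

Next we describe the harmonic cocycles of $G$. The function
\[
\Psi(g):=\lim_{s\downarrow0}\frac{1-\varphi_s(g)}{s}=\int_K\beta(kgo)\,dk
\]
is smooth and conditionally negative definite. Viewed on $X$, it is the unique smooth radial function with $\Psi(o)=0$ and $\Delta\Psi=D$. Writing $\Psi(g)=\psi(|g|)$, we therefore have
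\[
\psi'(r)=\frac{D}{A(r)}\int_0^rA(u)\,du,\qquad\psi''(r)=D-\frac{A'(r)}{A(r)}\psi'(r).
\]
As $r\to\infty$, $A(r)$ is a constant times $e^{Dr}(1+O(e^{-2r}))$, and $A'(r)/A(r)=D+O(e^{-2r})$. Since $D\geq1$, it follows that
\begin{equation}\label{eqn:psi}
\psi'(r)=1+O(e^{-r}),\qquad\psi''(r)=O(e^{-r}).
\end{equation}

\begin{lem}\label{lem:decay}
Let $\rho$ be a continuous orthogonal representation of $G$ with a cocycle $b$ such that $\|b(g)\|^2=\Psi(g)$. There are finitely many vectors $v_i$, whose $G$-translates have closed span containing $b(G)$, and a constant $C$ such that
\[
C^{-1}e^{-|g|}\leq\sum_{i,j}|\ang{\rho(g)v_i,v_j}|\leq Ce^{-|g|}\qquad\text{whenever }|g|\geq1.
\]
\end{lem}
\begin{proof}
The cocycle vanishes on $K$, so $F(go):=b(g)$ is a well-defined map on $X$. It satisfies $F(o)=0$ and $\|F(x)-F(y)\|^2=\psi(d(x,y))$. The kernel $\ang{F(x),F(y)}$ is thus smooth on $X\times X$, and hence $F$ is smooth. Let $(e_i)$ be an orthonormal basis of $T_oX$ and put $v_i:=dF_o(e_i)$. From $F(gx)=\rho(g)F(x)+b(g)$ we get $dF_{go}(ge_i)=\rho(g)v_i$. Integrating $dF$ along paths shows that $b(G)$ lies in the closed span of these vectors.

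The matrix $(\ang{\rho(g)v_i,v_j})_{i,j}$ represents, in orthonormal bases, the mixed second derivative
\[
-\tfrac12\,\partial_x\partial_y\,\psi(d(x,y))\qquad\text{at }(x,y)=(go,o).
\]
Let $r=|g|$, and identify the two tangent spaces by parallel transport along the geodesic joining them. In the direction of the geodesic, this bilinear form equals $\frac12\psi''(r)$. In a normal direction of curvature $-\alpha^2$, the Jacobi field with boundary values $0$ and $1$ is $\sinh(\alpha u)/\sinh(\alpha r)$. So the mixed derivative of $d(x,y)$ in that direction is $-\alpha/\sinh(\alpha r)$, and there are no cross terms. The singular values of the matrix are therefore
\[
\frac{|\psi''(r)|}{2},\qquad\frac{\psi'(r)}{2\sinh r},\qquad\frac{\psi'(r)}{\sinh2r},
\]
with multiplicities $1$, $m_1$, and $m_2$. As $m_1\geq1$ and $\psi'>0$, the estimate follows from (\ref{eqn:psi}).
\end{proof}

The upper estimate in this lemma recovers the cocycles used in \cite{Sha00a,Sin11}.

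\begin{prop}\label{prop:upper}
Every discrete subgroup $\Lambda<G$ has a proper cocycle into an orthogonal representation whose complexification is an $\ell^p$-representation for all $p\geq2$ with $p>D$.
\end{prop}
\begin{proof}
Since $\Psi$ is continuous and conditionally negative definite, there are $\rho$ and $b$ as in Lemma~\ref{lem:decay} with $b(G)$ total. By (\ref{eqn:psi}), $b$ is proper. The vectors $\xi=\rho(g)v_i$ are total, and each satisfies $|\ang{\rho(\gamma)\xi,\xi}|\leq C_\xi e^{-|\gamma|}$. This function of $\gamma$ lies in $\ell^p(\Lambda)$ for $p>D$.
\end{proof}

The lower estimate leads to a vanishing theorem. To pass from a lattice to $G$ we use the following result of Shalom \cite[Section 3]{Sha00a}: \emph{if $\Gamma$ is a lattice in $\SO(n,1)^\circ$ with $n\geq4$ or in $\PU(n,1)$ with $n\geq2$, and $\pi$ is a unitary representation of $\Gamma$ on a separable Hilbert space with $H^1(\Gamma,\pi)\neq0$, then the continuous cohomology $H^1(G,\Ind_\Gamma^G\pi)$ is non-zero.} For cocompact lattices this is the usual induction of cocycles. For the others it rests on their square-integrability (see also \cite[Section 1]{BFS13}). The groups it covers are exactly those with $D>2$.

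\begin{prop}\label{prop:vanishing}
Suppose $D>2$. Let $\Gamma<G$ be a lattice, and let $\pi$ be a unitary representation of $\Gamma$ on a separable Hilbert space. Assume there are $s<D-1$ and $C>0$ such that $\|\pi(a)\|\leq Ce^{sR}$ whenever $R\geq1$ and $|a|\leq f_R$. Then $H^1(\Gamma,\pi)=0$.
\end{prop}
\begin{proof}
Fix $t$ with $\max\{s,D/2\}<t<D-1$, and let $\rho=\Ind_\Gamma^G\pi$. We first show that $\rho$ is $t$-summable. Choosing the phases of $a$ appropriately, the hypothesis gives $\sum_{|\gamma|\leq R}|\ang{\pi(\gamma)\xi,\xi}|\leq Ce^{sR}\|\xi\|^2$. Hence $\sum_\gamma|\ang{\pi(\gamma)\xi,\xi}|w_t(\gamma)<\infty$ for every $\xi$. The functions
\[
\xi_\phi(x):=\sum_{\gamma\in\Gamma}\phi(x\gamma)\pi(\gamma)\xi,\qquad\phi\in C_c(G),
\]
are total in the space of $\rho$, and
\[
\ang{\rho(g)\xi_\phi,\xi_\phi}=\sum_{\gamma\in\Gamma}\ang{\pi(\gamma)\xi,\xi}\int_G\phi(g^{-1}x\gamma)\overline{\phi(x)}\,dx.
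\]
The integral vanishes unless $|g|\geq|\gamma|-c$, for a constant $c$ depending on $\phi$. So
\[
\int_G|\ang{\rho(g)\xi_\phi,\xi_\phi}|w_t(g)\,dg\leq e^{tc}\|\phi\|_1^2\sum_{\gamma\in\Gamma}|\ang{\pi(\gamma)\xi,\xi}|w_t(\gamma)<\infty,
\]
as claimed. Lemma~\ref{lem:convolution}.(2), applied to $G$, now gives
\begin{equation}\label{eqn:average}
\int_{B_R}|\ang{\rho(g)\eta,\eta'}|\,dg\leq C'e^{tR}\|\eta\|\|\eta'\|
\end{equation}
for all $R\geq1$ and \emph{all} vectors $\eta,\eta'$.

Suppose $H^1(\Gamma,\pi)\neq0$. By Shalom's result, $G$ has a continuous affine isometric action $g\cdot\eta=\rho(g)\eta+b(g)$ with no fixed point. For a compactly supported probability measure $\mu$ on $G$, put $T_\mu\eta:=\int g\cdot\eta\,d\mu(g)$, so that $T_\mu T_{\mu'}=T_{\mu*\mu'}$. Let $\nu$ be a probability measure with a smooth bi-$K$-invariant density bounded by $2\cdot1_{B_R}/\vol(B_R)$. For large $R$, (\ref{eqn:average}) shows $\|\rho(\nu)\|<1$. Then $T_\nu$ has a unique fixed point, which we may take to be the origin.

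This point is fixed by $K$, because $\nu$ is left $K$-invariant. Bi-$K$-invariant measures commute under convolution, so by uniqueness it is also fixed by $T_\mu$ for every bi-$K$-invariant $\mu$. Thus $F(go):=b(g)$ is well-defined on $X$, and $F(go)=\int F(gho)\,d\mu(h)$ for all such $\mu$. Taking $\mu=\nu$ shows that $F$ is smooth, and the mean value property then shows that it is harmonic. Therefore $\Delta\|F\|^2=2\|dF\|_{\mathrm{HS}}^2$. By equivariance the right-hand side is constant, and it is non-zero as there is no fixed point. Since $\|F\|^2$ is radial and vanishes at $o$, it is a positive multiple of $\Psi$.

After rescaling $b$, we may apply Lemma~\ref{lem:decay} to the underlying real Hilbert space. For large $R$ it gives
\[
\sum_{i,j}\int_{B_R}|\ang{\rho(g)v_i,v_j}|\,dg\geq c'e^{-R}\vol(B_R\setminus B_1)\geq c''e^{(D-1)R}
\]
with $c''>0$. As $t<D-1$, this contradicts (\ref{eqn:average}).
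\end{proof}

The last ingredient is a bound for the conjugation representation.

\begin{lem}\label{lem:kappa}
Let $\Gamma<G$ be discrete and $s>\max\{D/2,D-2\}$. There is a constant $C$ with $\|\kappa(f_R)\|\leq Ce^{sR}$ for all $R\geq1$.
\end{lem}
\begin{proof}
The representation $\kappa$ is a direct sum of representations $\ell^2(\Gamma/Z)$, where $Z$ is the centralizer in $\Gamma$ of some $\gamma\neq1$. The constant in Lemma~\ref{lem:convolution}.(2) does not depend on the representation. So it suffices to show that each $\ell^2(\Gamma/Z)$ is weakly contained in an $s$-summable representation.

If $\gamma$ has no fixed point in $X$, then it has one or two fixed points on the boundary, and $Z$ preserves this set. Stabilizers of boundary points in $G$ are amenable, so the discrete group $Z$ is amenable. Thus $\ell^2(\Gamma/Z)\prec\lambda$, and $\lambda$ is $s$-summable.

Otherwise the fixed set of $\gamma$ is a complete totally geodesic submanifold $Y\subset X$, on which $Z$ acts properly. In the real case $\gamma$ preserves orientation, so $\dim Y\leq n-2$. In the complex case $Y$ is a complex submanifold of complex dimension at most $n-1$. Either way, the volume entropy of $Y$ is at most $\max\{0,D-2\}<s$, and so $\sum_{z\in Z}w_s(z)<\infty$. The coefficient of the basis vector $\delta_{hZ}$ is the indicator function of $hZh^{-1}$. Hence $\ell^2(\Gamma/Z)$ is $s$-summable.
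\end{proof}

\begin{thm}\label{thm:main}
For every lattice $\Gamma<G$ one has $p_c(L(\Gamma))=\max\{2,D\}$. In particular, $p_c(L(\Gamma))=n-1$ if $G=\SO(n,1)^\circ$ with $n\geq3$, and $p_c(L(\Gamma))=2n$ if $G=\PU(n,1)$ with $n\geq2$.
\end{thm}
\begin{proof}
Propositions~\ref{prop:upper} and \ref{prop:gaussian} give $p_c(L(\Gamma))\leq\max\{2,D\}$. For the reverse inequality, suppose $2\leq p<D$ and $L(\Gamma)$ is not $p$-rigid. Then $D/2\leq D/p'=D-D/p<D-1$, so we can choose $s$ with
\[
\max\{D/p',\,D-2\}<s<D-1 .
\]
Since $sp'>D$, we have $w_s\in\ell^{p'}(\Gamma)$, and Lemma~\ref{lem:convolution}.(1) gives $r_p(f_R)\leq Ce^{sR}$ for all $R\geq1$. By Lemma~\ref{lem:kappa}, a bound of the same form holds for $\|\kappa(f_R)\|$. Theorem~\ref{thm:transfer} therefore produces a representation $\pi$ with $H^1(\Gamma,\pi)\neq0$ and $\|\pi(a)\|\leq Ce^{sR}$ whenever $|a|\leq f_R$. This contradicts Proposition~\ref{prop:vanishing}.
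\end{proof}

Combining this with Proposition~\ref{prop:stable} gives the following.

\begin{cor}\label{cor:dimension}
Let $\Gamma$ and $\Lambda$ be lattices with $L(\Gamma)$ stably isomorphic to $L(\Lambda)$.
\begin{enumerate}[label=(\arabic*)]
\item If $\Gamma<\SO(n,1)^\circ$ and $\Lambda<\SO(m,1)^\circ$ with $n,m\geq3$, then $n=m$.
\item If $\Gamma<\PU(n,1)$ and $\Lambda<\PU(m,1)$ with $n,m\geq2$, then $n=m$.
\item If $\Gamma<\SO(n,1)^\circ$ and $\Lambda<\PU(m,1)$ with $n,m\geq2$, then $n=2m+1$.
\end{enumerate}
\end{cor}

The standard sources of $L^2$-rigidity are property (T), property Gamma, and tensor product decompositions \cite{Pet09}. The factors considered here have none of these features, but Proposition~\ref{prop:L2} applies to them when $D>2$.

\begin{cor}\label{cor:L2}
Let $\Gamma$ be a lattice in $\SO(n,1)^\circ$ with $n\geq4$, or in $\PU(n,1)$ with $n\geq2$. Then $L(\Gamma)$ is $L^2$-rigid, and $\sigma(A,\tau)=1$ for every finitely generated weakly dense unital $*$-subalgebra $A\subset L(\Gamma)$ containing a non-amenability set.
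\end{cor}

The critical exponent also obstructs certain embeddings.

\begin{cor}\label{cor:free}
Let $\Gamma<G$ be a lattice. Let $\Lambda$ be a discrete subgroup of a group $G'$ from the same two families, with volume entropy $D'$. Suppose there is a unital inclusion $L(\Gamma)\subset L(\Lambda)$ such that $L^2(L(\Lambda))\ominus L^2(L(\Gamma))$ is weakly contained in the coarse $L(\Gamma)$-bimodule. Then $D\leq\max\{2,D'\}$. In particular, if $D>2$, then $L(\Gamma)*Q$ is not a free group factor for any tracial von Neumann algebra $Q$.
\end{cor}
\begin{proof}
Let $p>\max\{2,D'\}$. Let $(N,\theta_{1/k})_k$ be the $p$-deformation of $L(\Lambda)$ built in Proposition~\ref{prop:gaussian} from the proper cocycle of Proposition~\ref{prop:upper}. By the hypothesis and Subsection~\ref{subsec:schatten}, it is also a $p$-deformation of $L(\Gamma)$. The operator $E_{L(\Lambda)}\circ\theta_t$ is compact on $L^2(L(\Lambda))$ by (\ref{eqn:multiplier}). Thus $\ang{\theta_t(u_\gamma),u_\gamma}\to0$ as $\gamma\to\infty$ in $\Gamma$, for each $t>0$, and the deformation is not uniform on $L(\Gamma)$. Theorem~\ref{thm:main} gives $D\leq p$.

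For the last assertion, every countable free group is a discrete subgroup of $\SO(2,1)^\circ$, and $L^2(L(\Gamma)*Q)\ominus L^2(L(\Gamma))$ is a multiple of the coarse bimodule.
\end{proof}

\begin{rem}
Our methods leave two natural questions open. First, $\SO(2m+1,1)^\circ$ and $\PU(m,1)$ have the same volume entropy, so the critical exponent does not separate their lattices. Second, we do not know whether Corollary~\ref{cor:free} holds for arbitrary inclusions $L(\Gamma)\subset L(\Lambda)$. Step 3 in the proof of Theorem~\ref{thm:transfer} needs a bound for the conjugation action of $\Gamma$ on the whole ambient algebra, and we have no such bound for a general inclusion.
\end{rem}

\end{document}
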